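\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cons}[thm]{Construction}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\def\F{\mathbf{F}}
\def\diag{\operatorname{diag}}

\begin{document}

\title{Tight packings and the asymptotic existence\\ of Hadamard matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of $k$-subsets of a $v$-set, any two of which share at most $c$ points, is an {\it abundant packing} if it has more than $v$ members. This forces $v\ge k^2/c$. F\"uredi, Kostochka and Kumbhat showed that the bound is asymptotically sharp for fixed $c$. We consider fixed $k/c$, where tight packings come from Hadamard matrices and their generalizations. We prove that for every $m$ there is a Hadamard matrix of order $2^em$ with $e\le C^{\log^* m}$. Earlier constructions needed $e$ of order $\log m$. Hence the gaps between the orders of Hadamard matrices grow more slowly than any fixed iterate of the logarithm. The same holds for generalized Hadamard matrices over each finite field.

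As an application, for each prime power $q$ and $c=\lfloor n/q^2\rfloor$ we determine the choosability with separation $\chi_\ell(K_n,c)$ up to an error of the same slow growth.
\end{abstract}

\section{Preliminaries on packings}\label{s1}

Let $1\le c<k$. A $(v,k,c+1)$ {\em packing} is a family of $k$-subsets (blocks) of $[v]:=\{1,\dots,v\}$ in which two blocks have at most $c$ common points. By Johnson's bound~\cite{Johnson}, a packing with $b$ blocks satisfies
\begin{equation}\label{johnson}
v\ge \frac{bk^2}{(b-1)c+k}.
\end{equation}
Following F\"uredi, Kostochka and Kumbhat~\cite{FKK}, call the packing {\em abundant} if $b>v$, and write $v_0(k,c+1)$ for the least $v$ that admits an abundant packing. They proved that $v_0(k,c+1)=(1+o(1))k^2/c$ when $c$ is fixed and $k\to\infty$.

The lower bound holds without an error term:
\begin{equation}\label{rankin}
v_0(k,c+1)\ge k^2/c.
\end{equation}
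This is known in coding theory, see~\cite{AVZ}. Indeed, project the characteristic vectors of the blocks onto the hyperplane orthogonal to $(1,\dots,1)$. If $v<k^2/c$, then their pairwise inner products are at most $c-k^2/v<0$, and a space of dimension $v-1$ contains at most $v$ such vectors (Rankin~\cite{Rankin}).

A {\em Hadamard matrix} is a square $\pm1$ matrix with orthogonal rows. One of order $4c$ exists if and only if equality can hold in~\eqref{johnson} with $k=2c$ and $b=v=4c-1$. The Hadamard conjecture asserts that this happens for every $c$.

Let $\F$ be the field with $q$ elements. A $k\times k$ matrix $(h_{ij})$ over $\F$ is a {\em generalized Hadamard matrix} if the difference of any two distinct rows contains each element of $\F$ exactly $c=k/q$ times. The case $q=2$ corresponds to ordinary Hadamard matrices. Given such a matrix, take the $qk$ blocks $\{(j,h_{ij}+a):j\in[k]\}$, where $i\in[k]$ and $a\in\F$, and the further block $[c]\times\F$. They form an abundant packing on $[k]\times\F$. Thus
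\begin{equation}\label{tight}
v_0(qc,c+1)=q^2c\quad\text{if a generalized Hadamard matrix of order $qc$ over $\F$ exists.}
\end{equation}

All logarithms have base $2$. We write $\log^{(j)}$ for the $j$-fold iterate, and $\log^*x$ for the least $j\ge0$ with $\log^{(j)}x\le1$.

\section{Main result and an application}\label{s2}

We show that when $k/c$ is a prime power, a very weak divisibility condition gives equality in~\eqref{rankin}.

\begin{thm}\label{main}
For every prime power $q$ there is an integer $C=C(q)$ with the following property. If the positive integer $k$ is divisible by
$$D(k):=(2q)^{C^{\log^*k}},$$
then there is a generalized Hadamard matrix of order $k$ over $\F$, and so $v_0(k,k/q+1)=qk$.
\end{thm}

Note that $D(x)=o(\log^{(j)}x)$ for every fixed $j$, and that $D(k)$ divides $D(x)$ for $k\le x$. The most important case is $q=2$.

\begin{thm}\label{had}
There is an absolute constant $C$ such that a Hadamard matrix of order $2^em$ exists for all integers $m\ge1$ and $e\ge C^{\log^*m}$. For every fixed $j$ and all large $x$, the interval $[x-\log^{(j)}x,\,x]$ contains the order of a Hadamard matrix.
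\end{thm}

The Hadamard conjecture predicts that $e=2$ is enough. Seberry~\cite{Seberry} proved that $e=2\log m+O(1)$ suffices. The coefficient $2$ was lowered to $2/3$ by Craigen~\cite{Craigen}, to $3/8$ by Craigen, Holzmann and Kharaghani~\cite{CHK}, to $1/5$ by Livinskyi~\cite{Liv}, and to $3/20$ by Du and Jiang~\cite{DJ}. The last is the best bound known to us. De Launey~\cite{dL} reached $\varepsilon\log m+2$ for a set of $m$ of positive density. These results allow gaps as long as a fixed power of $x$ between the orders near $x$. De Launey and Gordon~\cite{dLG} obtained $x/(\log x)^{1-o(1)}$ orders up to $x$, while Theorem~\ref{had} gives more than $x/\log^{(j)}x$. For earlier results on generalized Hadamard matrices see~\cite{Butson,Jung,dLD}.

We build the matrices from polynomials. Below, $\chi$ stands for an arbitrary nontrivial additive character of $\F$, and $z$ for an arbitrary complex number with $|z|=1$. A {\em flat polynomial of length $m$} is an expression $\sum_{i=0}^{m-1}\chi(a_i)z^i$, where the $a_i\in\F$ do not depend on $\chi$. An {\em $(s,m)$-array} is an $s\times s$ matrix $A=A(z)$ of flat polynomials of length $m$ such that, for all $\chi$ and $z$,
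\begin{equation}\label{array}
AA^*=A^*A=smI.
\end{equation}
Here $A^*$ is the conjugate transpose. Such matrices are known as complete complementary codes~\cite{TL,SH}. By the orthogonality of characters, an $(s,1)$-array with $s>1$ is the same as a generalized Hadamard matrix of order $s$. Put
$$g:=2q^4.$$
Sections~\ref{s3}--\ref{s5} are devoted to the following.

\begin{cons}\label{cons}
There is an integer $C_0=C_0(q)$ such that a $(g^e,m)$-array exists for all integers $m\ge1$ and $e\ge C_0^{\log^*m}$.
\end{cons}

Both theorems follow quickly. Since~\eqref{array} is an identity of Laurent polynomials, we may substitute for $z$ the cyclic shift matrix of order $m$. This turns an $(s,m)$-array into an $(sm,1)$-array.

For Theorem~\ref{main} take $C=4C_0$ and $e=C_0^{\log^*k}$. Then $g^e$ divides $(2q)^{4e}$, which divides $D(k)$. Apply Construction~\ref{cons} with $m=k/g^e$, and use~\eqref{tight}.

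For $q=2$ we have $g=2^5$, so we get a Hadamard matrix of order $2^em$ with $e=5C_0^{\log^*m}$. Sylvester's doubling covers all larger $e$, and also the case $m=1$. This proves the first part of Theorem~\ref{had} with $C=5C_0$. For the second part, apply Theorem~\ref{main} to the largest multiple of $D(x)$ not exceeding $x$.

Abundant packings were introduced in~\cite{FKK} in order to study list colorings. A {\em $(k,c)$-list} for a graph $G$ gives each vertex a set of $k$ colors, so that the sets of adjacent vertices share at most $c$ colors. The parameter $\chi_\ell(G,c)$ of Kratochv\'{\i}l, Tuza and Voigt~\cite{KTV} is the smallest $k$ for which every $(k,c)$-list admits a proper coloring. By~\cite{FKK}, $\chi_\ell(K_n,c)\sim\sqrt{cn}$ for fixed $c$. In Section~\ref{s6} we obtain an almost bounded error term for $c=\lfloor n/q^2\rfloor$.

\section{Products and sums of arrays}\label{s3}

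We show that lengths of arrays can be multiplied without changing the size $s$, and added at the cost of roughly squaring it. First we need a substitute for the sign $-1$. The use of quadratic forms for this purpose goes back to Butson~\cite{Butson} and Jungnickel~\cite{Jung}.

\begin{claim}\label{signs}
There are $(q^2,1)$-arrays $H_1,H_2,H_3,H_4$ with $H_1^*H_2+H_3^*H_4=0$.
\end{claim}

\begin{proof}
Let $\phi$ be a quadratic form on $\F^2$ whose polar form $\beta(x,y)=\phi(x+y)-\phi(x)-\phi(y)$ is nondegenerate. Choose an invertible linear map $M$ such that $\beta(y,My')=y\cdot y'$, the standard dot product. The matrices
$$P_{xy}=\chi\big(\beta(x,y)-\phi(y)\big),\qquad Q_{xy}=\chi\big(\phi(x+My)\big)\qquad (x,y\in\F^2)$$
have orthogonal columns, since $\beta$ is nondegenerate. The identity
$$\phi(x+My')-\beta(x,y)+\phi(y)=\phi(x+My'-y)+y\cdot y'$$
gives $(P^*Q)_{yy'}=\chi(y\cdot y')\sum_x\chi(\phi(x))$. The last sum is $q$ for $\phi(x)=x_1x_2$. It is $1-(q+1)=-q$ for the norm form of the quadratic extension of $\F$. These two forms give the pairs $(H_1,H_2)$ and $(H_3,H_4)$.
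\end{proof}

Let $K_1=\binom{H_1}{H_3}$ and $K_2=\binom{H_2}{H_4}$. These $2q^2\times q^2$ matrices satisfy
\begin{equation}\label{K}
K_1^*K_1=K_2^*K_2=2q^2I,\qquad K_1^*K_2=0.
\end{equation}
In particular, $G:=(K_1\ K_2)\otimes H_1$ is a $(g,1)$-array.

The next lemma is a standard construction for complementary codes, cf.~\cite{TL,SH}.

\begin{lem}\label{prod}
Let $A$ be an $(s,m)$-array and $B$ an $(s,n)$-array, where $g$ divides $s$. Then there are arrays with parameters $(gs,m)$, $(s,gm)$ and $(s,smn)$.
\end{lem}

\begin{proof}
Write $\Delta_r=\diag(1,z^m,\dots,z^{(r-1)m})$, and take
$$G\otimes A,\qquad A\cdot\big((\Delta_gG)\otimes I_{s/g}\big),\qquad A(z)\,\Delta_s\,B(z^{sm}).$$
In each entry of these matrices, every exponent in the required range arises exactly once. Since $\Delta_r$ is unitary, \eqref{array} holds with the constants $gsm$, $gsm$ and $s^2mn$, respectively.
\end{proof}

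To add lengths we use the familiar $2\times2$ array for two commuting matrices, as in Craigen's work~\cite{Craigen}. We make the matrices commute by letting them act on different tensor factors. This creates zero entries, which we remove by passing to a shift-and-multiply basis in the sense of Werner~\cite{Werner}.

\begin{lem}\label{sum}
Let $s$ be a power of $g$. If there are an $(s,m)$-array and an $(s,n)$-array, then there is a $(gs^2,m+n)$-array.
\end{lem}

\begin{proof}
Let $A_0$ and $B_0$ be the given arrays, and let $H$ be an $(s,1)$-array, say a tensor power of $G$. Index their rows and columns by $\mathbb Z_s$. The matrices $A=A_0\otimes I_s$ and $B=I_s\otimes B_0$ commute. Define the $s^2\times s^2$ matrix $T$ by
$$T_{(d,h),(x,y)}=\begin{cases}H_{hx}&\text{if }y=x+d,\\ 0&\text{otherwise.}\end{cases}$$
Its rows are orthogonal, so $TT^*=T^*T=sI$. For every $s\times s$ matrix $X$ we have
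$$\big(T(X\otimes I)\big)_{(d,h),(x,y)}=H_{h,y-d}X_{y-d,x},\qquad
\big(T(I\otimes X)\big)_{(d,h),(x,y)}=H_{hx}X_{x+d,y}.$$
Hence all entries of $TA$ and $z^{m-1}TA^*$ are flat of length $m$, and all entries of $TB$ and $z^{n-1}TB^*$ are flat of length $n$. Consider the $q^2s^2\times2q^2s^2$ matrices
\begin{align*}
U&=\big(\,H_1\otimes TA\quad\ \ H_2\otimes z^{n-1}TB^*\,\big),\\
V&=\big(\,H_3\otimes z^mTB\quad\ \ H_4\otimes z^{m+n-1}TA^*\,\big).
\end{align*}
Both diagonal blocks of $U^*U+V^*V$ equal $q^2s^2(m+n)I$. The upper right block is
$$sz^{n-1}\big(H_1^*H_2\otimes A^*B^*+H_3^*H_4\otimes B^*A^*\big),$$
which vanishes by Claim~\ref{signs}. So $U^*U+V^*V=q^2s^2(m+n)I$.

Put $W=K_1\otimes U+K_2\otimes V$. This is a square matrix of order $gs^2$, and \eqref{K} gives $W^*W=gs^2(m+n)I$. In the left half, the entries of $U$ use the exponents $0,\dots,m-1$ and those of $V$ use $m,\dots,m+n-1$. In the right half, the two ranges are $0,\dots,n-1$ and $n,\dots,m+n-1$. Thus every entry of $W$ is flat of length $m+n$.
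\end{proof}

Let $\tau(m)$ be the least $e\ge1$ for which a $(g^e,m)$-array exists. Then $\tau(1)=1$, and $\tau(m)$ is finite by Lemma~\ref{sum}. By Lemma~\ref{prod}, a $(g^e,m)$-array exists for every $e\ge\tau(m)$. If $\tau(m_1),\dots,\tau(m_r)\le e$, then
\begin{align}
\tau(g^jm_1\cdots m_r)&\le e\qquad\text{for all }j\ge(r-1)e,\label{P}\\
\tau(m_1+\dots+m_r)&\le4re.\label{S}
\end{align}
For~\eqref{P}, apply Lemma~\ref{prod} repeatedly with $s=g^e$. For~\eqref{S}, add the numbers in pairs, in $\lceil\log r\rceil$ rounds. By Lemma~\ref{sum} each round at most doubles the largest value of $\tau+1$, so at the end it is at most $2r(e+1)$.

\section{Sums of smooth numbers}\label{s4}

The bound in~\eqref{P} does not grow with the number of factors. We therefore want to write a given integer as a short sum of long products. Call a positive integer {\em $y$-smooth} if none of its prime factors exceeds $y$.

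\begin{lem}\label{smooth}
There is an absolute integer constant $R$ such that, for all large $N$, every $n\in[N]$ is a sum of at most $R$ numbers that are $(\log N)^R$-smooth.
\end{lem}

This is not new: much sharper results were obtained by Harper~\cite{Harper} and by Drappeau and Shao~\cite{DS}. We include a short proof of the weak form that we need. Implied constants in this section are absolute, and $\|x\|$ is the distance from $x$ to the nearest integer.

Let $K=\lceil\log N\rceil$. Cut $[K^{100},2K^{100}]$ into $K$ equal intervals. By Chebyshev's estimate there are an integer $y\in[K^{100},2K^{100}]$ and a set $\mathcal P$ of at least $y/K^2$ primes in $[y,(1+1/K)y]$. For $0\le r\le K$, let $w_r$ be the product of $r$ independent uniformly chosen elements of $\mathcal P$. Then $y^r\le w_r\le3y^r$, and $w_r$ takes each value with probability at most $r!/|\mathcal P|^r\le(K^3/y)^r$.

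\begin{claim}\label{swap}
Let $0\le r\le K$, $1\le j\le K$ and $\varepsilon<1/(6y^j)$. If $\Pr(\|\alpha w_r\|\le\varepsilon)>(K^4/y)^j$, then $\alpha$ is within $\varepsilon y^{-r}$ of a fraction whose denominator is a product of fewer than $j$ primes from $\mathcal P$.
\end{claim}

\begin{proof}
Call a sequence in $\mathcal P^r$ {\em good} if its product $w$ satisfies $|\alpha w-a|\le\varepsilon$ for an integer $a$. Its fraction $a/w$ is then within $\varepsilon y^{-r}$ of $\alpha$. If the claim fails, then each good sequence has a set $J$ of $j$ positions whose entries divide the reduced denominator of its fraction.

Fix $J$ and the entries outside $J$, and let $w$ be the product of these entries. Suppose that two good completions have products $wx$ and $wx'$, with integers $a$ and $a'$. Then $|ax'-a'x|\le\varepsilon(x+x')<1$, so they have the same fraction. Its denominator has at most $K$ prime divisors. Hence there are at most $K^j$ ways to fill $J$ as required. So the probability of a good sequence is at most $\binom rj(K/|\mathcal P|)^j\le(K^4/y)^j$, a contradiction.
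\end{proof}

\begin{proof}[Proof of Lemma~\ref{smooth}]
Let $y^2\le M\le N$. Choose $r\ge0$ with $y^2\le M/y^r<y^3$, and put $U=\lfloor M/y^r\rfloor$. Let $\xi=uw_r$, where $u$ is uniform in $[U]$ and independent of $w_r$. Then $\xi$ is $y^3$-smooth and $\xi\le3M$. Write $\psi(\alpha)=\mathbb E\exp(2\pi i\alpha\xi)$. We show that, for $0<\eta\le1/2$,
\begin{equation}\label{arcs}
|\psi(\alpha)|\ge\eta\quad\Longrightarrow\quad
\Big|\alpha-\frac ad\Big|\le\frac{\eta^{-160}}{M}\ \text{ for some integers $a$ and }1\le d\le\eta^{-160}.
\end{equation}
We use the fact that if $|\psi(\alpha)|\ge\eta$, then any conditional expectation of $\exp(2\pi i\alpha\xi)$ has modulus at least $\eta/2$ with probability at least $\eta/2$.

Suppose first that $\eta\ge y^{-1/20}$. Given $w_r$, the average over $u$ has modulus at most $1/(2U\|\alpha w_r\|)$. So $\|\alpha w_r\|\le1/(\eta U)$ with probability at least $\eta/2$. By Claim~\ref{swap} with $j=1$ we get $\|\alpha\|\le2/(\eta M)$, which is enough.

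Now let $\eta<y^{-1/20}$, and take the least $j$ with $y^{-j/20}\le\eta$. Then $j\ge2$ and $y^j\le\eta^{-40}$. If $2j>r$, then $M<y^{3j}$ and \eqref{arcs} is trivial. Otherwise write $\xi=uwxx'$ with independent factors, where $w$ is distributed as $w_{r-2j}$, and $x,x'$ as $w_j$. Condition on $u$ and $w$, and put $\beta=\alpha uw$ and $X=3y^j$. Dirichlet's theorem gives a reduced fraction $a/d$ with $d\le y^{7j/4}$ and $|d\beta-a|\le y^{-7j/4}$. The Cauchy--Schwarz inequality and Vinogradov's standard estimate (see~\cite{Vaughan}) yield
\begin{align*}
\big|\mathbb E\exp(2\pi i\beta xx')\big|^2
&\le\Big(\frac{K^3}{y}\Big)^{2j}\sum_{|h|<X}\min\big(X,\|h\beta\|^{-1}\big)\\
&=O\Big(y^{-1.94j}\,\big(X/d+1\big)\big(X+d\log 2d\big)\Big).
\end{align*}
If $d>y^{j/4}$, then this is $O(y^{-0.19j}\log X)$, which is less than $\eta^2/4$. So $d\le y^{j/4}$ with probability at least $\eta/2$. Hence there are fixed $u\le U$ and $d\le y^{j/4}$ such that
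$$\Pr\big(\|du\alpha\, w\|\le y^{-7j/4}\big)\ge\tfrac12\eta\, y^{-j/4}>(K^4/y)^j.$$
By Claim~\ref{swap}, $du\alpha$ is within $y^{2j-r}\le y^{4j}/M$ of a fraction with denominator at most $y^j$. Since $duy^j\le y^{4j}\le\eta^{-160}$, dividing by $du$ proves~\eqref{arcs}.

By~\eqref{arcs}, the set of $\alpha\in[0,1]$ with $|\psi(\alpha)|\ge\eta$ has measure $O(\eta^{-480}/M)$. Summing over dyadic $\eta$ we get $\int_0^1|\psi|^{500}=O(1/M)$. This integral equals $\sum_n\Pr(\sigma=n)^2$, where $\sigma$ is the sum of $250$ independent copies of $\xi$. So $\sigma$ takes $\Omega(M)$ values, and all of them are at most $750M$.

Let $S$ consist of all sums of at most $250$ numbers that are $y^3$-smooth, together with all integers larger than $N$. It contains $[y^3]$. Taking $M=n/750$ for $y^3<n\le N$, we see that $|S\cap[n]|\ge\delta n$ for every $n$, with an absolute $\delta>0$. By Schnirelmann's theorem, every positive integer is a sum of $O(1)$ elements of $S$. For $n\le N$ no summand exceeds $N$. Since $y^3\le(\log N)^{301}$, the lemma follows.
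\end{proof}

\section{Construction of the arrays}\label{s5}

We now obtain Construction~\ref{cons}. In this section constants may depend on $q$, and digits are taken in base $g$. Let
$$\Theta(L):=\max\{\tau(m):1\le m<g^L\}.$$
Each such $m$ is a sum of at most $gL$ powers of $g$, and $\tau(g^j)=1$ by~\eqref{P}. So~\eqref{S} gives
\begin{equation}\label{crude}
\Theta(L)\le4gL.
\end{equation}
The main step is the following recursion.

\begin{lem}\label{rec}
There is a constant $C_2$ such that $\Theta(L)\le C_2\,\Theta(\lfloor(\log L)^3\rfloor)$ for all large $L$.
\end{lem}

Fix a large $L$. Let $h$ be the least integer with $g^h>(L\log g)^R$, and put $e_0=\Theta(2h)$. Then $h=O(\log L)$, and $e_0\le8gh$ by~\eqref{crude}. We first treat numbers that end in many zeros.

\begin{claim}\label{zeros}
Let $\ell\le L$ be a positive multiple of $8g$. If $n$ is a positive multiple of $g^\ell$ and $n<g^{8\ell}$, then $\tau(n)\le C_1e_0$, where $C_1=896gR$.
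\end{claim}

\begin{proof}
Put $\lambda=\ell/(8g)$. Cutting the digits of $n$ into strings of length $\lambda$, we write $n$ as a sum of at most $56g$ numbers $g^jx$ with $j\ge\ell$ and $1\le x<g^\lambda$. Apply Lemma~\ref{smooth} with $N=g^L$ to each $x$. Now $n$ is a sum of at most $56gR$ numbers of the same form, in which all prime factors of $x$ are less than $g^h$.

Multiply the prime factors of such an $x$ one at a time, and start a new product whenever the current one reaches $g^h$. This gives $x=m_1\cdots m_r$, where all $m_i<g^{2h}$, and $m_i\ge g^h$ for $i<r$. Thus $(r-1)h<\lambda$, and so $(r-1)e_0\le8g\lambda\le j$. Hence $\tau(g^jx)\le e_0$ by~\eqref{P}. Finally, apply~\eqref{S}.
\end{proof}

A general number splits into about $\log L$ pieces of this kind, and adding that many pieces is too expensive. We combine them by multiplication instead.

\begin{proof}[Proof of Lemma~\ref{rec}]
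Let $g^{L-1}\le m<g^L$. Put $\ell_i=8g\cdot2^i$, and choose $r$ with $L/8<\ell_r\le L/4$. Set
$$e_1=8C_1e_0,\qquad j=re_1=O\big((\log L)^2\big).$$
Let $u$ be the largest integer with $u\equiv1\pmod{g^{\ell_0}}$ and $g^ju\le m$. Then $m_0:=m-g^ju$ satisfies $0\le m_0<g^{j+\ell_0}$. Since $L$ is large, $u\ge g^{L/2}$.

We define positive integers $\pi_0,\dots,\pi_r$ with $\pi_i\equiv u\pmod{g^{\ell_i}}$. Start with $\pi_0=1$. Given $\pi_i$, which is coprime to $g$, let $f_i$ be the least positive residue of $u\pi_i^{-1}$ modulo $g^{2\ell_i}=g^{\ell_{i+1}}$, and put $\pi_{i+1}=\pi_if_i$.

The number $f_i-1$ is a multiple of $g^{\ell_i}$, possibly zero, and it is less than $g^{2\ell_i}$. So Claim~\ref{zeros} and~\eqref{S} give $\tau(f_i)\le e_1$. Since $\pi_r=f_0\cdots f_{r-1}$, we obtain $\tau(g^j\pi_r)\le e_1$ from~\eqref{P}. Moreover,
$$\pi_r<g^{2(\ell_0+\dots+\ell_{r-1})}<g^{2\ell_r}\le u.$$
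Now write
$$m=m_0+g^j\pi_r+g^j(u-\pi_r).$$
The last term is a positive multiple of $g^{\ell_r}$, and it is less than $g^L<g^{8\ell_r}$. So Claim~\ref{zeros} applies to it. Omitting $m_0$ if it is zero, we conclude from~\eqref{S} that
$$\tau(m)\le12\max\{\Theta(j+\ell_0),\,e_1\}\le96C_1\,\Theta(\lfloor(\log L)^3\rfloor).$$
This holds for all numbers with exactly $L$ digits, once $L$ exceeds a constant $L_0$. The right side is nondecreasing in $L$, and numbers with at most $L_0$ digits have $\tau\le4gL_0$. So we can take $C_2=\max\{96C_1,4gL_0\}$.
\end{proof}

For large $L$ we have $(3\log\log L)^3\le\log L$, so two applications of Lemma~\ref{rec} give $\Theta(L)\le C_2^2\,\Theta(\lfloor\log L\rfloor)$. After at most $\log^*L$ such steps the argument is bounded, and thus $\Theta(L)=O(C_2^{2\log^*L})$. Since $\tau(1)=1$ and $\tau(m)\le\Theta(m)$, there is an integer $C_0$ with $\tau(m)\le C_0^{\log^*m}$ for all $m$. This completes Construction~\ref{cons}, and with it the proofs of Theorems~\ref{main} and~\ref{had}.

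\section{List colorings}\label{s6}

We return to the problem of Kratochv\'{\i}l, Tuza and Voigt.

\begin{thm}\label{list}
Let $q$ be a prime power, and let $D$ be as in Theorem~\ref{main}.\\
$(i)$ If $c=\lfloor n/q^2\rfloor\ge1$, then $\sqrt{cn}-D(n)<\chi_\ell(K_n,c)\le\lceil\sqrt{cn}\,\rceil$.\\
$(ii)$ If $D(qc)$ divides $qc$, then $\chi_\ell(K_n,c)=qc+1$ for all $n\in[q^2c+1,\ q^2c+2q+1]$.
\end{thm}

\begin{proof}
It was deduced in~\cite{FKK} from Hall's theorem that, for $k>c$,
\begin{equation}\label{hall}
\chi_\ell(K_n,c)>k\quad\Longleftrightarrow\quad v_0(k,c+1)<n.
\end{equation}
Together with~\eqref{rankin}, this gives the upper bound in $(i)$.

For the lower bound, let $k$ be the largest multiple of $D(n)$ that is less than $n/q$. Then $k\ge\sqrt{cn}-D(n)$, and we may assume $k>0$. The integer $c'=k/q$ is at most $c$, and $v_0(k,c'+1)=qk<n$ by Theorem~\ref{main}. Hence $\chi_\ell(K_n,c)\ge\chi_\ell(K_n,c')>k$.

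In $(ii)$, Theorem~\ref{main} gives $v_0(qc,c+1)=q^2c$, and \eqref{rankin} gives $v_0(qc+1,c+1)\ge q^2c+2q+1$. Now apply~\eqref{hall}.
\end{proof}

Our method stops short of a bounded exponent, because each use of Lemma~\ref{rec} costs a constant factor. For $q=2$ the following is a well-known weak form of the Hadamard conjecture.

\begin{conj}
In Theorem~\ref{main}, the number $D(k)$ can be replaced by an integer that depends only on $q$.
\end{conj}

We have not treated ratios $k/c$ other than prime powers. Nor do our results decide the conjecture of~\cite{FKK} that $K_n$ maximizes $\chi_\ell(G,c)$ among $n$-vertex graphs.

\end{document}
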